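\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textnormal{(\roman*)}}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\me}{\mathbf e}
\newcommand{\bw}{\mathbf w}
\newcommand{\bB}{\mathbf B}
\newcommand{\bF}{\mathbf F}
\newcommand{\SL}{\operatorname{SL}}
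\newcommand{\Prob}{\operatorname{Prob}}

\begin{document}

\title[Unitary representations of indefinite Kac--Moody groups]{Triviality of unitary representations of\\ indefinite real Kac--Moody groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a split real Kac--Moody group with a connected simply-laced diagram of indefinite type, such as $E_{10}(\R)$ or $E_{11}(\R)$, has no non-trivial continuous unitary representation. The existence of smooth or analytic vectors is not assumed. The proof combines two general results. The first attaches to a unitary representation a random seminorm on a highest weight module. The second is a lower bound for the size of almost invariant measures on certain nilpotent groups. As a consequence, these Kac--Moody groups have no non-trivial action with a quasi-invariant measure, and hence no $L^2$-automorphic spectrum beyond the trivial representation.
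\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

For a real reductive group, unitary representations are supplied by the Haar measure. They occur in $L^2$-spaces of the group, of its symmetric space and of its arithmetic quotients, and the spectral theory of automorphic forms is built on them.

A generalized Cartan matrix $A=(a_{ij})_{i,j\in I}$ defines a split real Kac--Moody group $G=G_A(\R)$, generated by one-parameter subgroups $U_\alpha=u_\alpha(\R)$ indexed by the real roots \cite{KP,Tits,Mar}. Outside finite type this group is not locally compact, and the first question of harmonic analysis is whether it has unitary representations at all. By a \emph{unitary representation} we will mean a homomorphism $\pi$ from $G$ to the unitary group of a Hilbert space such that each map $s\mapsto\pi(u_\alpha(s))$ is strongly continuous. This includes all representations that are continuous for the Kac--Peterson topology \cite{HKM}.

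In affine type there are examples coming from evaluation of loops, and there is also a theory of measures attached to loop groups \cite{Pic,Bav}. In indefinite type much less is known. Hartnick and K\"ohl \cite{HK} proved that irreducible two-spherical Kac--Moody groups of rank at least two over local fields have property (T), and Ershov, Rall and Zhang \cite{ERZ} gave another proof. Thus a unitary representation with almost invariant vectors has an invariant vector. To our knowledge, it was not known for any real group of indefinite type whether there is a non-trivial unitary representation.

The question also arises in string theory. The $E_{10}$ model of \cite{DHN} leads to a Laplace operator on the symmetric space of $E_{10}(\R)$ and on its quotient by $E_{10}(\Z)$, see \cite{BGH,KN}. Fleig, Kleinschmidt and Persson \cite{FKP} found evidence for automorphic representations of $E_{10}$ and $E_{11}$ analogous to the minimal and next-to-minimal representations of $E_8$, which are unitary.

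In this paper we answer the question for all simply-laced diagrams, and for many others. We work under the following hypothesis:
\begin{equation}\label{eq:star}\tag{$*$}
\parbox{0.82\textwidth}{$A$ is symmetric and indecomposable, and there is a proper subset $J\subsetneq I$ with $|J|\geq3$ such that $A_J=(a_{ij})_{i,j\in J}$ is of affine type.}
\end{equation}
It holds for every connected simply-laced diagram of indefinite type, in particular for $E_n$ with $n\geq10$.

Let $\delta$ be the primitive positive null root of $A_J$. Then $\lambda\coloneqq-\delta$ is a non-zero dominant weight for $A$. Let $L$ be the irreducible real module of highest weight $\lambda$, with highest weight vector $v$, and let $\cS$ be the set of all seminorms on $L$, with the $\sigma$-algebra generated by the evaluation maps. For a probability measure $\mu$ on $\cS$ and $g\in G$, let $\mu^g$ be the image of $\mu$ under $N\mapsto N\circ g$. We call $\mu$ \emph{continuous} if $\|\mu^{u_\alpha(s)}-\mu\|\to0$ as $s\to0$ for every real root $\alpha$. The norm of a measure is always its total variation.

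Our first result replaces a representation by a commutative object.

\begin{maintheorem}[Random seminorms, \S\ref{sec:seminorm}]\label{thm:seminorm}
Assume \eqref{eq:star}. If $G$ has a non-trivial unitary representation, then there is a continuous probability measure $\mu$ on $\cS$ such that $N(v)>0$ for $\mu$-almost every $N$.
\end{maintheorem}

The second result concerns finite-dimensional nilpotent groups. Let $\cA=\bigoplus_m\cA_m$ be the free associative algebra $\R\langle y_1,\dots,y_q\rangle$, graded by degree. Let $\Gamma_n$ be the group of $3\times3$ matrices over $\cA/\cA_{>n}$ whose part of degree zero is the identity matrix. The \emph{coordinates of degree $m$} of such a matrix are the coefficients of the monomials of degree $m$ in its entries. We denote the matrix units by $\me_{ij}$.

\begin{maintheorem}[Growth of almost invariant measures, \S\ref{sec:growth}]\label{thm:growth}
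Let $q$ be larger than a suitable absolute constant, and let $C\geq1$. There is no sequence of absolutely continuous probability measures $\nu_n$ on $\Gamma_n$, $n\geq1$, with both of the following properties.
\begin{enumerate}
\item\label{it:inv} For all $i\neq j$ and $1\leq l\leq q$, the left translates of $\nu_n$ satisfy
\[
\lim_{s\to0}\,\sup_n\|(1+sy_l\me_{ij})\nu_n-\nu_n\|=0.
\]
\item\label{it:box} With $\nu_n$-probability at least $\frac12$, for all $1\leq m\leq n$, all coordinates of degree $m$ have absolute value at most $\frac12(Cm^6)^m$.
\end{enumerate}
\end{maintheorem}

We will show that a measure $\mu$ as in Theorem~\ref{thm:seminorm} produces a sequence forbidden by Theorem~\ref{thm:growth}. This gives the main theorem.

\begin{maintheorem}[\S\ref{sec:proofs}]\label{thm:main}
Assume \eqref{eq:star}. Then every unitary representation of $G$ is trivial. In particular, this holds for $E_n(\R)$ for all $n\geq10$.
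\end{maintheorem}

\begin{maincorollary}[\S\ref{sec:proofs}]\label{cor:types}
Let $A$ be an indecomposable generalized Cartan matrix.
\begin{enumerate}
\item If $A$ is simply-laced, then $G_A(\R)$ has a non-trivial unitary representation if and only if $A$ is of finite or affine type.
\item If some principal submatrix of $A$ satisfies \eqref{eq:star}, then all unitary representations of $G_A(\R)$ and of $G_A(\C)$ are trivial. Here $A$ need not be symmetrizable.
\end{enumerate}
\end{maincorollary}

\begin{maincorollary}[\S\ref{sec:proofs}]\label{cor:actions}
Assume \eqref{eq:star}. Let $G$ act on a standard Borel space $\Omega$ in such a way that the maps $(s,\omega)\mapsto u_\alpha(s)\omega$ are Borel. Then, with respect to any quasi-invariant $\sigma$-finite measure on $\Omega$, every $g\in G$ acts as the identity almost everywhere.
\end{maincorollary}

Thus, however one completes the symmetric space of $E_{10}(\R)$ or the quotient $E_{10}(\Z)\backslash E_{10}(\R)$, there is no $L^2$-space on it carrying a non-trivial unitary representation of $E_{10}(\R)$. Also, the small representations of $E_{10}$ and $E_{11}$ proposed in \cite{FKP} cannot be unitary at the real place. The formulas of \cite{FKP} are not affected by this.

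\begin{remark}
Theorem~\ref{thm:main} is false over $\Q_p$. Let $\fg_{\Z_p}$ be the standard integral form of the Kac--Moody algebra. For $x$ conjugate to a real root vector, $\exp(\operatorname{ad}sx)$ preserves $\fg_{\Z_p}$ as soon as $sx\in p^2\fg_{\Z_p}$. Hence the permutation representation of $G_A(\Q_p)$ on the orbit of $\fg_{\Z_p}$ is continuous on root subgroups, and it is non-trivial. The decisive archimedean feature of our proof is the factor $\sqrt d$ in Lemma~\ref{lem:LW}.
\end{remark}

\begin{remark}
We do not decide the question for the indefinite matrices outside Corollary~\ref{cor:types}. These include the matrices of rank two and the hyperbolic extension of $A_1^{(1)}$.
\end{remark}

\begin{remark}
Topological groups without non-trivial unitary representations are called \emph{exotic}. Known examples include groups of measurable maps over pathological submeasures \cite{HC}, the group of increasing homeomorphisms of an interval \cite{Meg}, and unit groups of continuous rings \cite{ST}. The groups in Theorem~\ref{thm:main} are exotic although they are generated by finitely many copies of $\SL_2(\R)$.
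\end{remark}

Notation and standard facts are collected in \S\ref{sec:prel}. In \S\ref{sec:general} we consider the exponential growth rate, as $n\to\infty$, of the generators of the root subgroups $U_{\alpha+n\lambda}$. We show that it is independent of $\alpha$, and deduce that it transforms like the norm of a highest weight vector. This proves Theorem~\ref{thm:seminorm}. In \S\ref{sec:nilpotent}, which is independent of the other sections, we prove Theorem~\ref{thm:growth} by applying a Loomis--Whitney inequality in every degree. The two theorems are combined in \S\ref{sec:applications}.

\section{Preliminaries}\label{sec:prel}

Unless stated otherwise, we assume \eqref{eq:star}. Let $\fg$ be the derived Kac--Moody algebra of $A$ over $\R$, with simple roots $\alpha_i$, Weyl group $W$ and set of real roots $\Phi$. The root lattice carries the $W$-invariant form given by $(\alpha_i,\alpha_j)=a_{ij}$. Every root satisfies $(\alpha,\alpha)\leq2$, with equality for real roots. Let $G$ be the minimal simply connected Kac--Moody group. We recall the following facts from \cite{Kac,KP,Tits,Mar}.

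For $\alpha\in\Phi$ there is an $\mathfrak{sl}_2$-triple $(e_\alpha,h_\alpha,e_{-\alpha})$ of Chevalley generators. It integrates to a homomorphism $\varphi_\alpha\colon\SL_2(\R)\to G$, and $u_{\pm\alpha}(s)=\exp(se_{\pm\alpha})$. The elements $\alpha^\vee(c)=\varphi_\alpha(\operatorname{diag}(c,c^{-1}))$ generate the torus $T$. An element $\beta$ of the root lattice defines a character $t\mapsto t^\beta$ of $T$ with $\alpha^\vee(c)^\beta=c^{(\alpha,\beta)}$. For $w\in W$ let $\dot w$ be the product of the standard lifts of the simple reflections along a reduced word. Then
\begin{equation}\label{eq:conj}
tu_\alpha(s)t^{-1}=u_\alpha(t^\alpha s),\qquad \dot wu_\alpha(s)\dot w^{-1}=u_{w\alpha}(\pm s).
\end{equation}
If $\beta,\gamma\in\Phi$ and $(\beta,\gamma)\geq0$, then $\beta+\gamma$ is not a root, and $U_\beta$ commutes with $U_\gamma$. If $(\beta,\gamma)=-1$, then $\beta$ and $\gamma$ span a system of type $A_2$, whose root subgroups satisfy the relations of $\SL_3(\R)$. In particular
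\begin{equation}\label{eq:comm}
u_\beta(s)u_\gamma(s')u_\beta(-s)=u_\gamma(s')u_{\gamma+\beta}(\pm ss').
\end{equation}
Let $U^+$ and $U^-$ be the subgroups generated by the positive and the negative root subgroups. We have the Birkhoff decomposition
\begin{equation}\label{eq:Birkhoff}
G=\bigsqcup_{w\in W}U^-\dot wTU^+.
\end{equation}

The matrix $A_J$ is of untwisted affine ADE-type other than $A_1^{(1)}$. Its real roots form a single orbit of its Weyl group, and this orbit is stable under translation by $\delta$ \cite[Proposition~6.3]{Kac}. We fix two adjacent nodes of $J$ and denote by $\Psi$ the root system of type $A_2$ that they span. Then
\[
\Psi+\Z\lambda\subset\Phi,\qquad(\Psi,\lambda)=0,\qquad(\lambda,\lambda)=0.
\]
We have $(\lambda,\alpha_i)\geq0$ for all $i$. The inequality is strict if $i\notin J$ is adjacent to $J$, and such a node exists by \eqref{eq:star}. Since $\lambda$ is dominant, $\lambda-w\lambda$ is a non-negative combination of simple roots, and the stabilizer of $\lambda$ in $W$ is generated by simple reflections \cite[Proposition~3.12]{Kac}. The first of these facts gives
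\begin{equation}\label{eq:lorentz}
(\lambda,w\lambda)\leq0\qquad\text{for all }w\in W.
\end{equation}

The module $L$ is integrable, so $G$ acts on it, and it is spanned by $Gv$. Let $v^*$ be the linear form with $v^*(v)=1$ that vanishes on the lower weight spaces. For $g=u^-\dot wtu^+$ as in \eqref{eq:Birkhoff} we have
\begin{equation}\label{eq:minor}
v^*(gv)=\begin{cases}t^\lambda&\text{if }w\lambda=\lambda,\\0&\text{otherwise.}\end{cases}
\end{equation}

Now let $\pi$ be a unitary representation. Each $\pi\circ\varphi_\alpha$ is strongly continuous, because near the identity an element of $\SL_2(\R)$ is a word of fixed length in elementary matrices with continuously varying entries.

\begin{lemma}\label{lem:Mautner}
Let $A$ be any indecomposable generalized Cartan matrix, and let $\pi$ be a unitary representation of $G_A(\R)$ or $G_A(\C)$. A vector that is fixed by $u_\alpha(\R)$ for one real root $\alpha$ is fixed by the whole group.
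\end{lemma}

\begin{proof}
After conjugation, $\alpha=\alpha_i$ is simple. By the Mautner phenomenon \cite[\S1.4]{BHV}, the vector is fixed by $\varphi_{\alpha_i}(\SL_2(\R))$, and then by every root subgroup that is contracted by some $\alpha_i^\vee(c)$ with $c>0$. These include $U_{\pm\alpha_j}$ whenever $a_{ij}\neq0$. The lemma follows since the diagram is connected.
\end{proof}

Define self-adjoint operators $D_\gamma$ by $\pi(u_\gamma(s))=\exp(isD_\gamma)$. We use notation such as $\one[|D_\gamma|\leq b]$ for spectral projections. If finitely many real roots have pairwise non-negative products, then their operators $D_\gamma$ have a joint spectral measure. A unit vector $\psi$ then turns them into real random variables, and we write $\Prob_\psi$ for the corresponding probability. For an operator $\Theta$ and $g\in G$ we put $g\cdot\Theta=\pi(g)\Theta\pi(g)^{-1}$.

\section{General results}\label{sec:general}

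In this section we prove Theorem~\ref{thm:seminorm}. Passing to a cyclic subrepresentation orthogonal to the invariant vectors, we may assume that $\pi$ is non-zero and has no non-zero invariant vector. Its space is then separable, since the countable group generated by the $u_\alpha(\Q)$ has strongly dense image in $\pi(G)$. By Lemma~\ref{lem:Mautner}, every $D_\gamma$ is injective.

\subsection{Comparison of root subgroups}

The next two lemmas use spectral measures of abelian unipotent subgroups, as in the proofs of relative property (T) in \cite{BHV,Sha}.

\begin{lemma}\label{lem:compare}
For $\beta\in\Phi$ and a unit vector $\psi$ there is a function $\eta_{\beta,\psi}(c)$, tending to $0$ as $c\to\infty$, with the following property. Let $n\geq1$, and let $\gamma_1,\dots,\gamma_n\in\Phi$ satisfy $(\gamma_k,\beta)=-1$. Suppose that the $2n$ roots $\gamma_k$, $\gamma_k+\beta$ have pairwise non-negative products. Then for all $c>0$
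\[
\Prob_\psi\Bigl(\frac1n\sum_{k=1}^n\log^+\frac{|D_{\gamma_k+\beta}|}{|D_{\gamma_k}|}>c\Bigr)\leq\eta_{\beta,\psi}(c).
\]
\end{lemma}

\begin{proof}
Let $B$ be the event in question and put $\psi_s=\pi(u_\beta(s))\psi$. Then
\[
\Prob_\psi(B)\leq2\Prob_{\psi_s}(B)+2\|\psi_s-\psi\|^2.
\]
By \eqref{eq:comm}, the joint law of the pairs $(D_{\gamma_k},D_{\gamma_k+\beta})$ for $\psi_s$ is the image of their joint law for $\psi$ under the map $(x_k,z_k)\mapsto(x_k\pm sz_k,z_k)$. For real $x$ and $z\neq0$ we have
\[
\int_\R\log^+\frac{|z|}{|x\pm sz|}\,ds=2.
\]
Hence Markov's inequality gives $\int_\R\Prob_{\psi_s}(B)\,ds\leq2/c$. Averaging the first inequality over $0\leq s\leq c^{-1/2}$, we see that we can take
\[
\eta_{\beta,\psi}(c)=4c^{-1/2}+2\sup_{0\leq s\leq c^{-1/2}}\|\psi_s-\psi\|^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:uncertainty}
There is $\kappa\in(0,1)$ such that
\[
\one[|D_\gamma|\leq b]+\one[|D_{-\gamma}|\leq b']\leq2-\kappa
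\]
for all $\gamma\in\Psi+\Z\lambda$ and all $b,b'>0$ with $bb'\leq\kappa^2$.
\end{lemma}

\begin{proof}
Fix $\alpha,\beta\in\Psi$ with $(\alpha,\beta)=-1$. Using \eqref{eq:conj} we may assume that $\gamma=\alpha$ and $b=b'$, and by monotonicity that $b=b'=\kappa$. If no $\kappa$ works, there are unit vectors $\psi_j$ with $\|\one[|D_{\pm\alpha}|\leq1/j]\psi_j\|\to1$ for both signs. Then $\|\pi(u_{\pm\alpha}(1))\psi_j-\psi_j\|\to0$.

The joint law of $(D_\beta,D_{\alpha+\beta})$ for $\psi_j$ has no atom at the origin, so it defines a probability measure on $\mathbb P^1(\R)$. The group $\varphi_\alpha(\SL_2(\R))$ acts on $U_\beta U_{\alpha+\beta}$ by the standard representation. Thus a weak limit point of these measures is invariant under a non-trivial upper and a non-trivial lower unipotent matrix. This is impossible, since the only invariant probability measure of a non-trivial unipotent matrix is the point mass at its fixed point.
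\end{proof}

\subsection{Invariance of growth rates}

Fix a non-principal ultrafilter on the positive integers. For $\alpha\in\Psi$ and $a\in\R$ define
\begin{equation}\label{eq:Theta}
\Theta^\pm_\alpha(a)\coloneqq\lim_{a'\downarrow a}\ \lim_n\ \one\bigl[|D_{\alpha\pm n\lambda}|\leq e^{a'n}\bigr].
\end{equation}
The inner limit is taken along the ultrafilter in the weak operator topology, and the outer limit is monotone. The operators $\Theta^\pm_\alpha(a)$ lie between $0$ and $1$ and increase with $a$. For fixed $\alpha$ and a fixed sign, they belong to the commutative von Neumann algebra generated by the groups $\pi(U_{\alpha\pm n\lambda})$, $n\geq0$.

We obtain invariance properties of these operators by writing them in several ways, each of which makes a part of the invariance evident. An argument of this kind is used for Fourier coefficients of automorphic forms in \cite[Theorem~B]{GGKPS}.

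\begin{proposition}\label{prop:Theta}
The operator $\Theta^\pm(a)\coloneqq\Theta^\pm_\alpha(a)$ does not depend on $\alpha\in\Psi$. Moreover:
\begin{enumerate}
\item\label{it:tight} $\Theta^\pm(a)\to1$ strongly as $a\to\infty$.
\item\label{it:hidden} $\Theta^\pm(a)$ commutes with $\pi(U_\beta)$ for every $\beta\in\Phi$ with $\pm(\beta,\lambda)\geq0$.
\item\label{it:torus} $t\cdot\Theta^+(a)=\Theta^+(a-\log|t^\lambda|)$ for $t\in T$.
\item\label{it:sum} $\Theta^+(a)+\Theta^-(b)\leq2-\kappa$ if $a+b<0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove the independence, \ref{it:tight} and \ref{it:hidden} for the upper sign. For the lower sign one replaces $\lambda$ by $-\lambda$.

Let $\alpha,\beta\in\Psi$ with $(\alpha,\beta)=-1$, and let $\psi$ be a unit vector. For $a'<a''$, Lemma~\ref{lem:compare} for the single root $\alpha+n\lambda$ gives
\[
\Prob_\psi\bigl(|D_{\alpha+n\lambda}|\leq e^{a'n}\bigr)\leq\Prob_\psi\bigl(|D_{\alpha+\beta+n\lambda}|\leq e^{a''n}\bigr)+\eta_{\beta,\psi}\bigl((a''-a')n\bigr).
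\]
Hence $\Theta^+_\alpha(a)\leq\Theta^+_{\alpha+\beta}(a)$. Going around the hexagon $\Psi$ proves the independence.

For \ref{it:tight}, put $\beta'=\lambda-\beta$ and consider the chain of roots
\[
\alpha,\quad\alpha+\beta,\quad\alpha+\lambda,\quad\alpha+\beta+\lambda,\quad\dots,\quad\alpha+n\lambda.
\]
The product of any two of them is $1$ or $2$. The steps of the chain are alternately $\beta$ and $\beta'$, and each step has product $-1$ with the root to which it is added. Applying Lemma~\ref{lem:compare} once to $\beta$ and once to $\beta'$, we obtain
\[
\Prob_\psi\bigl(|D_{\alpha+n\lambda}|>e^{2cn}|D_\alpha|\bigr)\leq\eta_{\beta,\psi}(c)+\eta_{\beta',\psi}(c).
\]
Therefore $\langle\Theta^+(2c)\psi,\psi\rangle\geq1-\eta_{\beta,\psi}(c)-\eta_{\beta',\psi}(c)$, and \ref{it:tight} follows.

For \ref{it:hidden}, given $\beta\in\Phi$ with $(\beta,\lambda)\geq0$, choose $\alpha\in\Psi$ with $(\alpha,\beta)\geq0$. This is possible since $\Psi=-\Psi$. Then $U_\beta$ commutes with $U_{\alpha+n\lambda}$ for all $n\geq0$, so $\pi(U_\beta)$ commutes with $\Theta^+_\alpha(a)$.

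Statement \ref{it:torus} follows from $t\cdot D_{\alpha+n\lambda}=t^\alpha(t^\lambda)^nD_{\alpha+n\lambda}$, since the constant $t^\alpha$ disappears in the outer limit of \eqref{eq:Theta}. For \ref{it:sum}, use $\Theta^+_\alpha$ and $\Theta^-_{-\alpha}$, and apply Lemma~\ref{lem:uncertainty} to $\gamma=\alpha+n\lambda$ for large $n$.
\end{proof}

Define projections
\[
P^\pm(a)\coloneqq\one\bigl[\Theta^\pm(a)>1-\kappa/2\bigr].
\]
They increase with $a$, because for a fixed sign the $\Theta^\pm(a)$ commute and increase. They tend strongly to $1$ as $a\to\infty$, because $1-P^\pm(a)\leq\frac2\kappa(1-\Theta^\pm(a))$.

\begin{proposition}\label{prop:commute}
For all $g\in G$ and $a,b\in\R$, the projections $g\cdot P^+(a)$ and $P^-(b)$ commute. Their product is zero if $e^{a+b}<|v^*(gv)|$.
\end{proposition}

\begin{proof}
Write $g=u^-\dot wtu^+$ as in \eqref{eq:Birkhoff}, and put $a'=a-\log|t^\lambda|$. By Proposition~\ref{prop:Theta}~\ref{it:hidden} and \ref{it:torus},
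\[
g\cdot P^+(a)=(u^-\dot w)\cdot P^+(a'),\qquad P^-(b)=u^-\cdot P^-(b).
\]
It is thus enough to consider $\dot w\cdot P^+(a')$ and $P^-(b)$.

The projection $\dot w\cdot P^+(a')$ commutes with $\pi(U_\beta)$ whenever $(\beta,w\lambda)\geq0$. Choose $\alpha\in\Psi$ with $(\alpha,w\lambda)\geq0$. By \eqref{eq:lorentz} we have $(\alpha-n\lambda,w\lambda)\geq0$ for all $n\geq0$. Hence $\dot w\cdot P^+(a')$ commutes with $\Theta^-_\alpha(b)$, and so with $P^-(b)$.

Suppose that $e^{a+b}<|v^*(gv)|$. By \eqref{eq:minor} we have $w\lambda=\lambda$ and $a'+b<0$. Then $\dot w$ lies in the group generated by the $U_{\pm\alpha_i}$ with $(\alpha_i,\lambda)=0$, so $\dot w\cdot P^+(a')=P^+(a')$. A unit vector $\psi$ in the ranges of both $P^+(a')$ and $P^-(b)$ would satisfy $\langle(\Theta^+(a')+\Theta^-(b))\psi,\psi\rangle>2-\kappa$. This contradicts Proposition~\ref{prop:Theta}~\ref{it:sum}.
\end{proof}

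\subsection{Random seminorms}\label{sec:seminorm}

We have not shown that the conjugates of $P^+(a)$ commute with each other. This is not needed, because we can pass to their central supports.

\begin{proof}[Proof of Theorem~\ref{thm:seminorm}]
Let $\cM$ be the von Neumann algebra generated by all the projections $g\cdot P^+(a)$, and let $\cZ$ be its center. Both are stable under $G$. Let $z(a)$ and $z'(b)$ be the smallest projections in $\cZ$ that dominate $P^+(a)$ and $P^-(b)$ respectively. Both families increase to $1$.

The range of $g\cdot z(a)$ is the closed $\cM$-invariant subspace generated by the range of $g\cdot P^+(a)$. By Proposition~\ref{prop:commute}, $P^-(b)$ commutes with $\cM$, and so it annihilates this subspace if $e^{a+b}<|v^*(gv)|$. Consequently
\begin{equation}\label{eq:central}
(g\cdot z(a))\,z'(b)=0\qquad\text{if }e^{a+b}<|v^*(gv)|.
\end{equation}

A commutative von Neumann algebra on a separable space has a separating unit vector $\psi$. We identify $\cZ$ with $L^\infty(\Omega)$ for a probability space $\Omega$, so that the expectation is the state defined by $\psi$, and we regard projections in $\cZ$ as events. The action of $G$ on $\cZ$ extends to an action by order-preserving automorphisms on the algebra of measurable functions modulo null sets. For $g\in G$ define a random variable with values in $[0,\infty)$ by
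\[
\varrho_g\coloneqq\inf\{e^a: a\in\Q,\ \text{the event }g\cdot z(a)\text{ occurs}\}.
\]
Then $h\cdot\varrho_g=\varrho_{hg}$. By \eqref{eq:central},
\begin{equation}\label{eq:lower}
\varrho_g\geq e^{-b}|v^*(gv)|\qquad\text{almost surely on the event }z'(b).
\end{equation}
For $f\in L$ put
\[
N(f)\coloneqq\operatorname*{ess\,inf}\Bigl\{\sum_j|c_j|\varrho_{g_j}: f=\sum_jc_jg_jv\Bigr\}.
\]
Here the sums are finite, $c_j\in\R$, $g_j\in G$, and the infimum is taken in the lattice of measurable functions modulo null sets. It is finite because $Gv$ spans $L$. For fixed $f,f',c,g$ we have almost surely
\[
N(f+f')\leq N(f)+N(f'),\qquad N(cf)=|c|N(f),\qquad g\cdot N(f)=N(gf).
\]
If $v=\sum_jc_jg_jv$, then $\sum_jc_jv^*(g_jv)=1$. Hence \eqref{eq:lower} gives $N(v)\geq e^{-b}$ on $z'(b)$. Letting $b\to\infty$, we see that $N(v)>0$ almost surely.

Choose a basis of $L$; it is countable. Outside a single null set, $N$ is a seminorm on the $\Q$-span of this basis, and so it extends uniquely to a seminorm on $L$. By the triangle inequality, the extension agrees almost surely with $N(f)$ for each fixed $f\in L$. Let $\mu$ be the law of this random element of $\cS$.

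For measurable $B\subset\cS$ we have $g\cdot\one[N\in B]=\one[N\circ g\in B]$. Indeed, this holds for the sets $\{N:N(f)<c\}$, and both sides respect complements and countable unions. It follows that
\[
|\mu^g(B)-\mu(B)|\leq2\|\pi(g)\psi-\psi\|,
\]
and therefore $\mu$ is continuous.
\end{proof}

\section{Nilpotent groups}\label{sec:nilpotent}

In this section $|S|$ denotes the Lebesgue measure of a set $S$. If a vector group $V$, equipped with Lebesgue measure, acts freely and properly and preserves the measure, then $|S/V|$ denotes the quotient measure of the set of orbits that meet $S$. The \emph{$V$-fiber} of $S$ at a point $\omega$ is the set $\{u\in V:u\omega\in S\}$. We use without further comment that projections of Borel sets are universally measurable.

\subsection{A Loomis--Whitney inequality}

We will use the Loomis--Whitney inequality \cite{LW} in the following form, see \cite{Fin}. If $K\subset(\R^p)^{d+1}$ is a Borel set and $\operatorname{pr}_k$ is the projection that forgets the $k$-th factor, then
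\begin{equation}\label{eq:LW}
|K|^d\leq\prod_{k=0}^d|\operatorname{pr}_kK|.
\end{equation}

Let $p\geq d\geq1$, and let $X=\R^p$, $Y=\R^d$ and $Z=X\otimes Y=\R^{pd}$. We let $x'\in X$ and $y'\in Y$ act on $X\times Y\times Z$ by
\begin{equation}\label{eq:Heis}
x'(x,y,z)=(x+x',y,z+x'\otimes y),\qquad y'(x,y,z)=(x,y+y',z).
\end{equation}
Inequalities of Loomis--Whitney type on two-step nilpotent groups can be found in \cite{FP,MZ}. We need a version in which the constant improves with the dimension. The first step of its proof is a refinement argument in the style of Christ \cite{Chr}.

\begin{lemma}\label{lem:LW}
There is an absolute constant $c_0>0$ with the following property. Let $a,b>0$, and let $S\subset[-\frac12,\frac12]^p\times[-\frac12,\frac12]^d\times Z$ be a Borel set with $0<|S|<\infty$, $a|S/X|\leq|S|$ and $b|S/Y|\leq|S|$. Then
\[
|S|\geq(c_0\sqrt d\,)^{pd}\,a^{d+1}\,b^{\,p+d^2+4d+1}.
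\]
\end{lemma}

\begin{proof}
Below, $c_1,c_2,c_3$ are positive absolute constants. For $y\in Y$ let $S_y\subset X\times Z$ be the slice of $S$, and put $\sigma_y(x,z)=z-x\otimes y$. Let $\bar S=\bigcup_yS_y$. Then
\[
|\bar S|=|S/Y|\leq|S|/b,\qquad\int|\sigma_yS_y|\,dy=|S/X|\leq|S|/a.
\]
Call $y$ \emph{good} if $|\sigma_yS_y|\leq4|S_y|/a$. The other values of $y$ contribute at most $|S|/4$ to $|S|=\int|S_y|\,dy$. For good $y$ we have
\begin{equation}\label{eq:good}
|\sigma_yS_y|\leq\frac{4|\bar S|}{a}\leq\frac{4|S|}{ab}.
\end{equation}
For $\omega\in\bar S$ let $Y_\omega$ be the set of good $y$ with $\omega\in S_y$, and let $S'=\{\omega:|Y_\omega|\geq b/4\}$. Since $|Y_\omega|\leq1$,
\[
|S'|\geq\int_{S'}|Y_\omega|\,d\omega\geq\tfrac34|S|-\tfrac b4|\bar S|\geq\tfrac12|S|.
\]

For $y^0,\dots,y^d\in Y$ let $\Delta$ be the absolute value of the determinant with rows $(1,y^k)$. Fix $\omega\in S'$, and choose the $y^k$ independently and uniformly in $Y_\omega$. Let $M$ be the covariance matrix of this uniform distribution. Expanding the determinant gives $\mathbb E\Delta^2=(d+1)!\det M$. The Gaussian distribution has maximal entropy for a given covariance, so $|Y_\omega|^2\leq(2\pi e)^d\det M$. Hence
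\[
\mathbb E\Delta^2\geq\Delta_0^2\coloneqq\Bigl(\frac d{2\pi e^2}\Bigr)^d\frac{b^2}{16}.
\]
By Hadamard's inequality, $\Delta^2\leq(d+1)^{d+1}$. Thus the probability that $\Delta^2\geq\Delta_0^2/2$ is at least $\frac12\Delta_0^2(d+1)^{-d-1}\geq c_1^db^2$. The set of such tuples in $Y_\omega^{d+1}$ therefore has measure at least $c_1^db^2(b/4)^{d+1}$.

We now integrate over $\omega\in S'$. All tuples lie in a cube of volume one. Hence there are good points $y^0,\dots,y^d$ such that the set $K\coloneqq\bigcap_kS_{y^k}$ and the determinant $\Delta$ satisfy
\begin{equation}\label{eq:tuple}
|K|\geq c_2^db^{d+3}|S|,\qquad\Delta\geq\Delta_0/\sqrt2\geq(c_3\sqrt d\,)^db.
\end{equation}

The linear map $X^{d+1}\to X\times Z$ given by $(x_k)\mapsto\sum_k(x_k,x_k\otimes y^k)$ has Jacobian $\Delta^p$. Its composition with $\sigma_{y^k}$ is $(x_j)\mapsto\sum_{j\neq k}x_j\otimes(y^j-y^k)$. This is $\operatorname{pr}_k$ followed by a linear isomorphism whose Jacobian is also $\Delta^p$. Applying \eqref{eq:LW} to the preimage of $K$ and using \eqref{eq:good}, we get
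\[
|K|^d\Delta^p\leq\prod_{k=0}^d|\sigma_{y^k}K|\leq\Bigl(\frac{4|S|}{ab}\Bigr)^{d+1}.
\]
Together with \eqref{eq:tuple}, this gives
\[
|S|\geq c_2^{d^2}b^{d(d+3)}(c_3\sqrt d\,)^{pd}b^p(ab/4)^{d+1}.
\]
The lemma follows since $d\leq p$.
\end{proof}

\subsection{Almost invariant measures}\label{sec:growth}

Lebesgue measure in the coordinates is a Haar measure on $\Gamma_n$. For $i\neq j$ and $1\leq m\leq n$ let $V^{ij}_m=1+\cA_m\me_{ij}$. This is a subgroup of $\Gamma_n$, which we identify with $\R^{q^m}$ using the basis of monomials. For distinct $i,l,j$ we have the commutator relation
\begin{equation}\label{eq:elem}
[1+x\me_{il},1+y\me_{lj}]=1+xy\,\me_{ij}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Suppose that the measures $\nu_n$ exist, and put $R_m=(Cm^6)^m$. Fix $n\geq4$. Let $\Sigma\subset\Gamma_n\times\R$ be the region between $0$ and the graph of a Borel density of $\nu_n$. We let $\Gamma_n$ act by left translation on the first factor. Then $|\Sigma|=1$ and $|u\Sigma\mathbin{\triangle}\Sigma|=\|u\nu_n-\nu_n\|$. Let $\Sigma_0$ be the part of $\Sigma$ on which the bounds in \ref{it:box} hold, so that $|\Sigma_0|\geq\frac12$.

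We will define numbers $t_m\geq0$ that do not depend on $n$, and put
\[
\theta_m\coloneqq4\,(R_me^{-t_m})^{q^m}.
\]
We will also construct Borel sets $\Sigma_0\supset\Sigma_3\supset\Sigma_4\supset\dots\supset\Sigma_n$ such that, for $3\leq m\leq n$,
\begin{equation}\label{eq:induction}
|\Sigma_m|\geq\tfrac14+2^{-m},\qquad|\Sigma_m/V^{ij}_k|\leq\theta_k^{-1}\quad\text{for }1\leq k\leq m,\ i\neq j.
\end{equation}
The contradiction will come from the fact that some $t_m$ is zero.

\emph{Degrees at most three.} Let $V$ be one of the $18$ groups $V^{ij}_k$ with $k\leq3$. By \eqref{eq:elem}, an element of $V$ close to the identity is a product of a bounded number of elements as in \ref{it:inv} with small parameters, by a formula independent of $n$. Hence there is a cube $O\subset V$ around the identity, independent of $n$, such that $|u\Sigma\mathbin{\triangle}\Sigma|\leq1/288$ for all $u\in O$. By Fubini's theorem and Markov's inequality, the points of $\Sigma$ at which the $V$-fiber of $\Sigma$ has measure less than $|O|/2$ form a set of measure at most $1/144$.

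Remove these $18$ sets from $\Sigma_0$ to get $\Sigma_3$. Then $|\Sigma_3|\geq\frac38$ and $|\Sigma_3/V|\leq2/|O|$. Thus \eqref{eq:induction} holds for $m=3$ if $t_1,t_2,t_3$ are large enough, independently of $n$.

\emph{The induction step.} For $m\geq4$ put
\[
k=\lfloor m/4\rfloor,\qquad k'=m-k,\qquad d=q^k,\qquad p=q^{k'}.
\]
Note that $p\geq d^3$ and $k\geq m/7$. Define
\begin{equation}\label{eq:recursion}
t_m\coloneqq\max\bigl\{0,\ (1+6/d)(t_{k'}+t_k)-m\bigr\}.
\end{equation}
Fix distinct $i,l,j$, and put $X=V^{il}_{k'}$, $Y=V^{lj}_k$ and $Z=V^{ij}_m$. Let $S$ be the set of points of $\Sigma_{m-1}$ at which the $Z$-fiber of $\Sigma_{m-1}$ has measure less than $\theta_m$. We claim that
\begin{equation}\label{eq:claim}
|S|\leq2\varepsilon,\qquad\text{where }\varepsilon=2^{-m}/12.
\end{equation}
Granting this, we define $\Sigma_m$ by removing these sets from $\Sigma_{m-1}$ for the six pairs $(i,j)$. Every $Z$-orbit that meets $\Sigma_m$ meets $\Sigma_{m-1}$ in measure at least $\theta_m$, so \eqref{eq:induction} follows.

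Suppose that \eqref{eq:claim} fails. By the induction hypothesis,
\[
\varepsilon\theta_{k'}|S/X|+\varepsilon\theta_k|S/Y|\leq2\varepsilon<|S|.
\]
Each of $|S/X|$, $|S/Y|$ and $|S|$ is an integral over the space of orbits of the group $H=XYZ$. Hence there is an $H$-orbit whose intersection $S^\circ$ with $S$ satisfies
\begin{equation}\label{eq:orbit}
\varepsilon\theta_{k'}|S^\circ/X|+\varepsilon\theta_k|S^\circ/Y|<|S^\circ|<\infty,
\end{equation}
where the measures are now taken inside the orbit.

Left multiplication by $1+x\me_{il}+y\me_{lj}+z\me_{ij}\in H$ adds $x$ to the part of degree $k'$ of the entry $(i,l)$, and adds $y$ to the part of degree $k$ of the entry $(l,j)$. Choose a base point of the orbit at which these two parts vanish, and use $(x,y,z)$ as coordinates on the orbit. Multiplication identifies $\cA_{k'}\otimes\cA_k$ with $\cA_m$, and the actions of $X$ and $Y$ become \eqref{eq:Heis}. Since $S\subset\Sigma_0$, on $S^\circ$ the vectors $x$ and $y$ lie in centered cubes with sides $R_{k'}$ and $R_k$.

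Divide $x$, $y$ and $z$ by $R_{k'}$, $R_k$ and $R_{k'}R_k$ respectively. By \eqref{eq:orbit}, the rescaled set satisfies the hypotheses of Lemma~\ref{lem:LW} with
\[
a=\varepsilon e^{-pt_{k'}},\qquad b=\varepsilon e^{-dt_k}.
\]
By the definition of $S$, all its $Z$-fibers have measure less than $\theta_m(R_{k'}R_k)^{-pd}$. Since $(x,y)$ ranges over a cube of volume one, we obtain
\[
4\Bigl(\frac{R_me^{-t_m}}{R_{k'}R_k}\Bigr)^{pd}>(c_0\sqrt d\,)^{pd}\,a^{d+1}\,b^{\,p+d^2+4d+1}.
\]
Take logarithms and divide by $pd$. For $q\geq10$ we have
\[
\log\frac1\varepsilon\leq m+3\leq d,\qquad\frac{d^2+4d+1}{p}\leq\frac6d\leq1,\qquad\log\frac{R_m}{R_{k'}R_k}\leq6m\log2\leq5m.
\]
Therefore
\[
t_m<(1+6/d)(t_{k'}+t_k)+5m+5-\log c_0-\frac m{14}\log q.
\]
If $q$ exceeds an absolute constant, the last four terms add up to at most $-m$. This contradicts \eqref{eq:recursion} and proves \eqref{eq:claim}.

\emph{Conclusion.} Suppose that $t_m>0$ for all $m\geq4$. Then
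\[
\frac{t_m}m\leq\bigl(1+6q^{-\lfloor m/4\rfloor}\bigr)\max\Bigl\{\frac{t_{k'}}{k'},\frac{t_k}k\Bigr\}-1.
\]
The product $\prod_{m\geq4}(1+6q^{-\lfloor m/4\rfloor})$ converges, so the sequence $t_m/m$ is bounded. Since $k$ and $k'$ tend to infinity with $m$, we get $\limsup t_m/m\leq\limsup t_m/m-1$, which is absurd.

Thus $t_m=0$ for some $m\geq4$, and we take $n=m$. The $V^{12}_m$-fibers of $\Sigma_0$ lie in cubes of side $R_m$. Hence \eqref{eq:induction} gives
\[
\tfrac14<|\Sigma_m|\leq R_m^{q^m}\,|\Sigma_m/V^{12}_m|\leq\tfrac14,
\]
a contradiction.
\end{proof}

\section{Applications to Kac--Moody groups}\label{sec:applications}

We return to the notation of \S\ref{sec:prel}. Fix $q$ as in Theorem~\ref{thm:growth} and put $r=6q$. We first find $r$ root subgroups that act on a subspace of $L$ in the same way as the generators of a free algebra with square-zero generators. We then bound a random seminorm on this subspace.

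\subsection{A free family of roots}

Choose a node $i_0\notin J$ adjacent to $J$, and put $\ell=(\lambda,\alpha_{i_0})\geq1$. Fix $\alpha\in\Psi$. The element $\tau=s_{\delta-\alpha}s_\alpha$ of $W$ acts on the root lattice by
\[
\tau\gamma=\gamma+(\gamma,\delta)\alpha-(\gamma,\alpha+\delta)\delta.
\]
For $1\leq j\leq r$ let $\beta_j=\tau^{3j}\alpha_{i_0}$. Then $\beta_j\equiv\alpha_{i_0}-3j\ell\alpha$ modulo $\Z\delta$. Thus $\beta_j$ is a positive real root, and $\beta_i-\beta_j$ has square length $18\ell^2(i-j)^2$. It follows that
\begin{equation}\label{eq:betas}
(\lambda,\beta_j)=\ell,\qquad(\beta_i,\beta_j)=2-9\ell^2(i-j)^2\leq-7\quad\text{for }i\neq j,
\end{equation}
and that $\beta_i-\beta_j$ is not a root. Put $E_j=e_{\beta_j}$, $F_j=e_{-\beta_j}$ and $H_j=h_{\beta_j}$. Then $E_jv=0$, $[E_j,F_j]=H_j$, and $[E_i,F_j]=0$ for $i\neq j$.

For a word $\bw=j_1\cdots j_n$ in the letters $1,\dots,r$ we write $|\bw|=n$, $F_\bw=F_{j_1}\cdots F_{j_n}$ and $\beta_\bw=\beta_{j_1}+\dots+\beta_{j_n}$. We call $\bw$ \emph{reduced} if no two adjacent letters are equal. Let $\mathcal T$ be the algebra of non-commutative power series in $x_1,\dots,x_r$ subject to the relations $x_j^2=0$. The monomials $x_\bw$ of reduced words form a topological basis of $\mathcal T$.

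The recursion in the next proof is of Berends--Giele type \cite{BG}. A closely related one is used to invert the momentum kernel in the theory of scattering amplitudes, see \cite{FMM}.

\begin{lemma}\label{lem:dual}
There are vectors $f_\bw\in L$, indexed by the reduced words, with $f_\emptyset=v$ and the following properties.
\begin{enumerate}
\item\label{it:shift} The series $\bF=\sum_\bw f_\bw\otimes x_\bw$ satisfies $u_{\beta_j}(s)\bF=(1+sx_j)\bF$ for all $j$ and $s$.
\item\label{it:size} Each $f_\bw$ is a linear combination of the vectors $F_{\bw'}v$, where $\bw'$ runs over all words of length $|\bw|$, and the sum of the absolute values of the coefficients is at most $2^{|\bw|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a reduced word $\bw=j_1\cdots j_n$ put
\[
\sigma_\bw=-\sum_{a<b}(\beta_{j_a},\beta_{j_b}),\qquad d_\bw=n\ell+\sigma_\bw.
\]
Suppose that $n\geq2$ and that the letter $j$ occurs $n_j$ times. Since $\bw$ is reduced, $n-n_j\geq\max\{1,n_j-1\}$. By \eqref{eq:betas},
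\[
\sigma_\bw\geq\sum_jn_j\bigl(\tfrac72(n-n_j)-(n_j-1)\bigr)\geq n.
\]
For $n\leq1$ we have $\sigma_\bw=0$, so $d_\bw\geq n$ in all cases. Define $b_\bw\in\fg$ for non-empty reduced words, and $f_\bw\in L$, by $b_j=F_j$, $f_\emptyset=v$ and
\[
\sigma_\bw b_\bw=\sum_{\substack{\bw=\bw'\bw''\\\bw',\bw''\neq\emptyset}}[b_{\bw'},b_{\bw''}]\quad(n\geq2),\qquad
d_\bw f_\bw=\sum_{\substack{\bw=\bw'\bw''\\\bw'\neq\emptyset}}b_{\bw'}f_{\bw''}\quad(n\geq1).
\]
Expand these expressions in the monomials $F_{\bw'}$. By induction, the sum of the absolute values of the coefficients is at most $2^{n-1}$ for $b_\bw$ and at most $2^n$ for $f_\bw$. This proves \ref{it:size}.

For series with coefficients in $\fg$ we use the bilinear operation given by $\{a\otimes x,a'\otimes x'\}=[a,a']\otimes xx'$. Put $\bB=\sum b_\bw\otimes x_\bw$. The definitions say that
\[
\{\bB,\bB\}=\sum\sigma_\bw b_\bw\otimes x_\bw,\qquad\bB\bF=\sum d_\bw f_\bw\otimes x_\bw.
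\]
We first prove, by induction on the degree, that
\begin{equation}\label{eq:EB}
[E_j,\bB]=H_j\otimes x_j+x_j\bB-\bB x_j.
\end{equation}
This is clear in degree one. In degree $n\geq2$, the induction hypothesis and the identity $\{\bB x_j,\bB\}=\{\bB,x_j\bB\}$ give
\begin{align*}
[E_j,\{\bB,\bB\}]&=\{H_j\otimes x_j,\bB\}+\{\bB,H_j\otimes x_j\}+x_j\{\bB,\bB\}-\{\bB,\bB\}x_j\\
&=\sum_\bw\bigl(\sigma_\bw-(\beta_j,\beta_\bw)\bigr)\,b_\bw\otimes(x_jx_\bw-x_\bw x_j).
\end{align*}
The number $\sigma_\bw-(\beta_j,\beta_\bw)$ equals $\sigma_{j\bw}$ if $j\bw$ is reduced, and equals $\sigma_{\bw j}$ if $\bw j$ is reduced. Dividing the coefficient of each monomial $x_{\bw'}$ of degree $n$ by $\sigma_{\bw'}$, we obtain \eqref{eq:EB} in degree $n$.

Next we prove that $E_j\bF=x_j\bF$, again by induction on the degree. In degree zero this says that $E_jv=0$. In positive degree, \eqref{eq:EB} and the induction hypothesis give
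\begin{align*}
E_j(\bB\bF)&=(H_j\otimes x_j+x_j\bB-\bB x_j)\bF+\bB x_j\bF\\
&=\sum_\bw\bigl((\lambda-\beta_\bw,\beta_j)+d_\bw\bigr)f_\bw\otimes x_jx_\bw.
\end{align*}
The number in parentheses equals $d_{j\bw}$ when $j\bw$ is reduced, and dividing by it completes the induction. Since $x_j^2=0$, we have $E_j^2\bF=0$, and \ref{it:shift} follows.
\end{proof}

\subsection{Growth of a random seminorm}

\begin{lemma}\label{lem:poly}
Let $\phi$ be a polynomial of degree at most $k$ in one real variable, with values in a real seminormed space. For $\Lambda>0$, the set of $s\in\R$ with $\|\phi'(s)\|>\Lambda\|\phi(s)\|$ has measure at most $2(k+1)^4/\Lambda$.
\end{lemma}

\begin{proof}
The span of the coefficients of $\phi$, modulo the vectors of seminorm zero, is a normed space of dimension $d\leq k+1$. In an Auerbach basis of this space we have $\max_j|a_j|\leq\|(a_1,\dots,a_d)\|\leq\sum_j|a_j|$. Let $\phi_1,\dots,\phi_d$ be the coordinates of $\phi$. If $\|\phi'(s)\|>\Lambda\|\phi(s)\|$, then $|\phi_j'(s)|>(\Lambda/d)|\phi_j(s)|$ for some $j$. Then $\phi_j\neq0$, and the partial fraction expansion of $\phi_j'/\phi_j$ shows that $s$ lies within distance $kd/\Lambda$ of a complex zero of $\phi_j$. There are at most $kd$ such zeros in total.
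\end{proof}

\begin{proposition}\label{prop:bound}
Let $\mu$ be a continuous probability measure on $\cS$ with $N(v)>0$ almost surely. Then there is $C_0\geq1$ such that, with probability at least $\frac12$,
\[
N(f_\bw)\leq(C_0m^6)^mN(v)
\]
for all $m\geq1$ and all reduced words $\bw$ of length $m$.
\end{proposition}

\begin{proof}
Put $M_m(N)=\max_{|\bw|=m}N(F_\bw v)$, where the maximum is taken over all words. Fix $j$, and let $B\subset\cS$ be the set of those $N$ for which
\begin{equation}\label{eq:bad}
\max_{|\bw|=m}N(F_jF_\bw v)>m^6M_m(N)
\end{equation}
holds for infinitely many $m$. We claim that $\mu(B)=0$.

If $|\bw|=m$, then $F_\bw v$ is killed by $E_j^{m+1}$, and its $H_j$-weight $(\lambda-\beta_\bw,\beta_j)$ is $O(m)$. By the representation theory of $\mathfrak{sl}_2$, it is killed by $F_j^{k+1}$ for some $k=O(m)$. Here the implied constants depend only on $r$ and $\ell$. Thus
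\[
\phi(s)=\bigl(u_{-\beta_j}(s)F_\bw v\bigr)_{|\bw|=m}
\]
is a polynomial of degree $O(m)$ with values in $L^{r^m}$. Fix $N\in\cS$, and give $L^{r^m}$ the seminorm that is the maximum of $N$ over the components. Then \eqref{eq:bad} for the seminorm $N\circ u_{-\beta_j}(s)$ is precisely the inequality $\|\phi'(s)\|>m^6\|\phi(s)\|$. By Lemma~\ref{lem:poly}, it holds on a set of measure $O(m^{-2})$.

By the Borel--Cantelli lemma, for each $N$ we have $N\circ u_{-\beta_j}(s)\notin B$ for almost all $s$. By Fubini's theorem, $\mu^{u_{-\beta_j}(s)}(B)=0$ for almost all $s$. Letting $s\to0$ through such values and using the continuity of $\mu$, we get $\mu(B)=0$.

Since $j$ was arbitrary, almost surely $M_{m+1}(N)\leq m^6M_m(N)$ for all large $m$. Hence $\sup_{m\geq1}m^{-6m}M_m(N)/N(v)$ is finite almost surely. The proposition now follows from Lemma~\ref{lem:dual}~\ref{it:size}.
\end{proof}

\subsection{Triviality of unitary representations}\label{sec:proofs}

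\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $G$ has a non-trivial unitary representation, and let $\mu$ be the measure given by Theorem~\ref{thm:seminorm}. We construct measures $\nu_n$ that contradict Theorem~\ref{thm:growth}.

Fix $n\geq1$, and let $L_n\subset L$ be the span of the $f_\bw$ with $|\bw|\leq n$. By Lemma~\ref{lem:dual}, this finite-dimensional space is stable under the groups $U_{\beta_j}$, and these groups fix $v$. For $N\in\cS$ with $N(v)>0$, the set
\[
K(N)=\{\xi\in L_n^*:\xi(v)=1,\ |\xi(f)|\leq N(f)/N(v)\text{ for all }f\in L_n\}
\]
is compact and convex, and it is non-empty by the Hahn--Banach theorem. Let $\xi_N$ be its centroid with respect to Lebesgue measure on its affine span. The support function of $K(N)$ is $f\mapsto\inf_{c\in\Q}\bigl(N(f+cv)/N(v)-c\bigr)$, and the centroid is a Borel function of a compact convex set. Hence $\xi_N$ depends measurably on $N$. Centroids commute with linear isomorphisms, so $\xi_{N\circ u}=\xi_N\circ u$ for $u\in U_{\beta_j}$.

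Enumerate the $r=6q$ matrices $y_l\me_{ii'}$, with $i\neq i'$ and $1\leq l\leq q$, as $\mathbf x_1,\dots,\mathbf x_r$. Their squares vanish, so $x_j\mapsto\mathbf x_j$ defines a homomorphism from $\mathcal T$ to the algebra of $3\times3$ matrices over $\cA/\cA_{>n}$. Put
\[
\gamma(N)=\sum_{\bw\text{ reduced},\ |\bw|\leq n}\xi_N(f_\bw)\,\mathbf x_\bw\in\Gamma_n.
\]
Lemma~\ref{lem:dual}~\ref{it:shift} gives
\begin{equation}\label{eq:equivariant}
\gamma(N\circ u_{\beta_j}(s))=(1+s\mathbf x_j)\gamma(N).
\end{equation}

Let $N$ have law $\mu$, and let $h$ be an independent random element of $\Gamma_n$ whose coordinates of positive degree are independent and uniform in $[-1,1]$. Let $\nu_n$ be the law of $\gamma(N)h$. It is absolutely continuous, and by \eqref{eq:equivariant}
\[
\|(1+s\mathbf x_j)\nu_n-\nu_n\|\leq\|\mu^{u_{\beta_j}(s)}-\mu\|.
\]
Thus condition \ref{it:inv} of Theorem~\ref{thm:growth} holds.

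A coordinate of degree $m$ of $\gamma(N)$ is a sum of at most $6^m$ numbers $\xi_N(f_\bw)$ with $|\bw|=m$. On the event of Proposition~\ref{prop:bound}, its absolute value is therefore at most $(6C_0m^6)^m$. A coordinate of degree $m$ of $\gamma(N)h$ is a sum of $3(m+1)\leq6^m$ products of a coordinate of $\gamma(N)$ of degree at most $m$ and a coordinate of $h$. Hence condition \ref{it:box} holds with $C=72C_0$. This contradicts Theorem~\ref{thm:growth}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:types}]
A connected simply-laced diagram that is not of finite type contains an extended Dynkin diagram with at least three nodes as a full subgraph. In indefinite type this subgraph is proper, so Theorem~\ref{thm:main} applies. In finite type, $G_A(\R)$ is a Lie group and has its regular representation. In affine type, evaluation of loops at $1$ maps $G_A(\R)$ onto a connected simple adjoint Lie group, continuously on root subgroups, and we pull back the regular representation of that group. This proves (i).

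For (ii), let $A'$ be a principal submatrix that satisfies \eqref{eq:star}, and let $\pi$ be a unitary representation of $G_A(\R)$ or $G_A(\C)$. By Theorem~\ref{thm:main}, the pull-back of $\pi$ to $G_{A'}(\R)$ is trivial. Thus every vector is fixed by $u_{\alpha_i}(\R)$ for each node $i$ of $A'$, and $\pi$ is trivial by Lemma~\ref{lem:Mautner}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:actions}]
Let $G$ act on $L^2(\Omega)$ by translations, twisted by the square root of the Radon--Nikodym derivative. This space is separable. The restriction of the action to each root subgroup is a weakly measurable unitary representation of $\R$, and so it is strongly continuous. By Theorem~\ref{thm:main}, the representation is trivial. Hence every $g\in G$ preserves every Borel set up to a null set. Applying this to a countable family of Borel sets that separates points, we see that $g$ is the identity almost everywhere.
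\end{proof}

\end{document}
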